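\documentclass[12pt]{article}
\usepackage[body={16cm,24cm}]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\w}{\omega}
\newcommand{\Wb}{\overline{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\stat}[2]{\par\medskip\noindent{\it #1.} #2\par\medskip}

\begin{document}
\begin{center}
{\Large\bf Gibbs states and the order parameter\\[2mm] of the chiral Potts model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We find all infinite-volume Gibbs states of the $N$-state chiral Potts model in its physical regime, for every $N$ and at every temperature below the critical one. There are exactly $N$ pure phases. They are translation invariant, and their order parameter is given by the formula conjectured by Albertini, McCoy, Perk and Tang and derived by Baxter under analyticity assumptions. Our proof uses neither such assumptions nor correlation inequalities. We show that the star-triangle relation itself forces translation invariance and allows one to change the rapidities in an arbitrary Gibbs state. We then continue to rapidities for which the model becomes the unitary discrete sine-Gordon model at a root of unity. There the winding number of the transfer matrix is a quasi-local charge with integer spectrum, whose zero eigenvalue selects the pure phases. At the critical (Fateev--Zamolodchikov) point we prove that the spontaneous magnetization vanishes for every $N$.
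\end{abstract}

\section{Introduction}

The solvable chiral Potts model \cite{AuY87,BPA88} is an $N$-state generalization of the two-dimensional Ising model. Its best known property is the formula for the order parameter,
\begin{equation}\label{magn}
\langle \w^{j\sigma}\rangle=k^{\,j(N-j)/N^2},\qquad \w=e^{2\pi i/N},\qquad j=1,\dots,N-1,
\end{equation}
conjectured in \cite{AMPT}. The modulus $k$ tends to $1$ at zero temperature, and $k=0$ is the Fateev--Zamolodchikov model \cite{FZ}. For $N=2$ the formula is that of Onsager and Yang.

Baxter \cite{Bax05} derived \eqref{magn} from functional relations, assuming certain analyticity properties in the thermodynamic limit. The algebraic derivations \cite{Iorgov,Bax10,AP11} compute matrix elements between selected eigenvectors at superintegrable rapidities, which for $N\ge3$ lie outside the regime of positive weights. To apply them to the statistical model one has to assume that the rapidities can be changed without affecting the bulk, and that the selected eigenvectors account for its pure phases. As far as we know, for $N\ge3$ even long-range order has been established only at low temperatures.

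For the Ising and ordinary Potts models the situation is much better. Their Gibbs states are classified \cite{Aiz,Hig,CDIV}, and Baxter's formulas at the first-order Potts transition were recently proved \cite{DAl}. These results rest on monotonicity and on the random-cluster representation, which are not available for chiral weights.

In this paper we solve the problem in the whole physical regime, defined in Section~2.

\stat{Theorem 1}{Let $N\ge2$ and $0<k<1$. For any pair of physical rapidities the chiral Potts model on the square lattice has exactly $N$ extremal Gibbs states $\mu_0,\dots,\mu_{N-1}$. They are translation invariant, they are permuted by the shift $\sigma\to\sigma+1$, and
\[
\mu_a(\w^{j\sigma})=\w^{ja}\,k^{\,j(N-j)/N^2},\qquad j=1,\dots,N-1 .
\]
Consequently $\langle\w^{j(\sigma_x-\sigma_y)}\rangle\to k^{2j(N-j)/N^2}$ as $|x-y|\to\infty$ in every Gibbs state.}

\stat{Theorem 2}{Let $N\ge2$ and $k=0$. Every Gibbs state is translation invariant and has $\langle\w^{\sigma}\rangle=0$. More generally, $\langle\w^{j\sigma}\rangle=0$ whenever $N$ does not divide $j^2$.}

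For $N=2,3$ Theorem~2 is known \cite{DST}, and $N=4$ is a point of the critical Ashkin--Teller line. For $N\ge5$ we know of no earlier proof.

Our starting point is the result of Bazhanov \cite{Baz} that the chiral Potts weights are the elementary factors of the evolution operator of the discrete quantum sine-Gordon model at a root of unity. The rapidities for which these factors are unitary form a closed loop, and this loop crosses the physical regime. We show that the winding number of the transfer matrix along the loop is a sum of exponentially localized operators. It has integer spectrum, so its gap cannot close, and its ground states can be followed from zero temperature to any $k>0$.

Section~2 contains the definitions. In Section~3 we prove translation invariance and a version of Baxter's $Z$-invariance \cite{BaxZ} valid for all Gibbs states. The integer charge is constructed in Section~4, and the order parameter of its ground states is computed in Section~5. In Section~6 we identify these states with the Gibbs states and prove both theorems. Two auxiliary results are proved in the appendices.

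\section{Chiral Potts model}

\subsection{The Boltzmann weights}

We follow the notation of \cite{Baz}. Let $k'=\sqrt{1-k^2}$. A rapidity $p=(x_p,y_p,s_p)$ is a solution of
\begin{equation}
kx_p^N=1-k's_p^{-N},\qquad ky_p^N=1-k's_p^{N}.
\end{equation}
The weights are the $N$-periodic functions
\begin{equation}\label{W}
W_{pq}(n)=\Big(\frac{s_p}{s_q}\Big)^n\prod_{l=1}^n\frac{y_q-\w^lx_p}{y_p-\w^lx_q},\qquad
\Wb_{pq}(n)=(s_ps_q)^n\prod_{l=1}^n\frac{\w x_p-\w^lx_q}{y_q-\w^ly_p}.
\end{equation}
They satisfy the star-triangle relation \cite{BPA88}
\begin{equation}\label{STR}
\sum_{d}\Wb_{qr}(b-d)W_{pr}(a-d)\Wb_{pq}(d-c)=R_{pqr}\,W_{pq}(a-b)\Wb_{pr}(b-c)W_{qr}(a-c),
\end{equation}
where $R_{pqr}$ does not depend on the spins. The Fourier transform $\widehat W(n)=\sum_a\Wb_{pq}(a)\w^{na}$ obeys
\begin{equation}\label{Four}
(y_p-\w^nx_qs_ps_q)\,\widehat W(n)=(y_q-\w^nx_ps_ps_q)\,\widehat W(n-1).
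\end{equation}

\subsection{The physical regime}

Let $0\le k<1$. For real $u$ define $v\in(0,\pi)$ by $\cos v=k\cos u$, and take the rapidity
\begin{equation}\label{phys}
x=e^{i(u-v)/N},\qquad y=e^{i(u+v)/N},\qquad s=e^{i(v-\pi/2)/N}\Big(\frac{\sin v+k\sin u}{k'}\Big)^{1/N}.
\end{equation}
For two such rapidities
\begin{equation}\label{ratio}
\frac{W_{uu'}(n)}{W_{uu'}(n-1)}=\frac{|s|}{|s'|}\,
\frac{\sin\big[(2\pi n+u-u'-v-v')/2N\big]}{\sin\big[(2\pi n+u'-u-v-v')/2N\big]}.
\end{equation}
The functions $u\pm v$ increase with $u$, and $v(u+\pi)=\pi-v(u)$. Hence the weights are positive for $0<u'-u<\pi$. This is the usual physical regime, in which $x_p,x_q,y_p,y_q,\w x_p$ follow each other on the unit circle. From \eqref{W} and \eqref{ratio},
\begin{gather}
\Wb_{uu'}(n)=W_{u',u+\pi}(n),\qquad W_{u+\pi,u'+\pi}(n)=W_{uu'}(-n),\label{cross}\\
\lim_{u'-u\to\pi}W_{uu'}(n)=\delta_{n,0},\qquad \Wb_{0,\pi/2}(n)=W_{0,\pi/2}(-n).\label{special}
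\end{gather}

Consider a tiling of the plane by unit rhombi, with spins on one of its two sublattices. Every rhombus carries two spins, at points $z$ and $z'=z+e^{iu}+e^{iu'}$ with $0<u'-u<\pi$. We give it the weight $W_{uu'}(\sigma_z-\sigma_{z'})$. By \eqref{cross} it does not matter which of the two points is called $z$, and \eqref{STR} relates the two tilings of any hexagon by three rhombi.

The square lattice model with rapidities $u,u'$ is the tiling with vertices $ae^{iu}+be^{iu'}$, $a,b\in\mathbb Z$, and spins at even $a+b$. It depends only on the unordered pair $u,u'$ modulo $\pi$. We denote its set of Gibbs states by $\G(u,u')$. Translations always mean those which preserve the spin sublattice.

We use three general facts \cite{Geo}. Every Gibbs state is a mixture of extremal ones. In an extremal state distant spins are asymptotically independent. A periodic Gibbs state is tangent to the pressure, regarded as a convex function of the interaction.

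\section{The star-triangle relation and Gibbs states}

In this section $0\le k<1$. We use \eqref{STR} as a coupling of measures, as is done for percolation in \cite{GM}.

\subsection{Passing a rapidity line through the lattice}

Let $u_1,u_2,u_3$ be distinct modulo $\pi$. Adding $\pi$ to some of them, we may assume that the vectors $f_l=e^{iu_l}$ do not lie in a half-plane. Regard $f_1,f_2,f_3$ as the basis of $\mathbb Z^3$ and put spins at the points with even sum of coordinates. Every unit square projects to a rhombus and so has a weight.

For a spin site $x$ let $\pi_x$ be the product of the three weights joining $x$ to the sites $x-f_l-f_m$, $l\ne m$, normalized to be a probability distribution in $\sigma_x$. Define $\tilde\pi_x$ in the same way with the sites $x+f_l+f_m$. For the unit cube with lowest corner $z$ and highest corner $z'$, relation \eqref{STR} says that
\begin{equation}\label{cube}
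\frac{\text{weight of the three faces at }z'}{\text{weight of the three faces at }z}
=\text{const}\times\begin{cases}\pi_{z'},&z\text{ odd},\\ 1/\tilde\pi_z,&z\text{ even}.\end{cases}
\end{equation}

Let $\Pi_n$ be the plane $x_3=n$. Given the spins on $\Pi_0$, the kernels $\pi_x$, $x\in\Pi_1$, define independent Markov chains along the lines $x+\mathbb Z(f_1+f_2)$. Their transition probabilities are bounded below. So each chain has a unique two-sided version, which mixes exponentially, uniformly in the spins on $\Pi_0$. In this way a measure on $\Pi_0$ has a \emph{forward extension} to $\Pi_0\cup\Pi_1$. The kernels $\tilde\pi_x$ similarly define the \emph{backward extension} of a measure on $\Pi_1$.

A measure is Gibbs for the formal weight $\prod_{\Pi_0}W\prod_{\Pi_1}\pi_x$ if and only if it is the forward extension of a Gibbs state on $\Pi_0$. Indeed, by uniqueness for the chains, the conditional law on $\Pi_1$ must be the one just described. A change of finitely many spins on $\Pi_0$ multiplies this law by the ratio of the affected factors $\pi_x$, and what remains is the Gibbs condition on $\Pi_0$.

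Now multiply \eqref{cube} over all cubes between the two planes. The side faces cancel, so that, as formal weights,
\begin{equation}\label{layer}
\prod_{\Pi_0}W\prod_{x\in\Pi_1}\pi_x\ \propto\ \prod_{\Pi_1}W\prod_{x\in\Pi_0}\tilde\pi_x .
\end{equation}
Thus \emph{the forward extension of a Gibbs state on $\Pi_0$ is the backward extension of a Gibbs state on $\Pi_1$, and conversely.}

\subsection{Translation invariance}

The next argument is of the Mermin--Wagner type \cite{MW,Pf}, with the rapidity $t=u_3$ in place of a continuous symmetry. It varies over the arc between $u_1+\pi$ and $u_2+\pi$.

Let $\mu\in\G(u_1,u_2)$, let $\mathsf P_t$ be its forward extension, and let $\mu_t$ be the marginal of $\mathsf P_t$ on $\Pi_1$. Fix $t_0$ and let $\tilde{\mathsf P}_t$ be the backward extension of $\mu_{t_0}$ with parameter $t$. At $t=t_0$ the two measures coincide, and we write $\langle\cdot\rangle$ for their expectation. Put
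\[
\xi_x=\partial_t\log\pi_x\quad(x\in\Pi_1),\qquad \xi_x=-\partial_t\log\tilde\pi_x\quad(x\in\Pi_0).
\]
Both $\mathsf P_t$ and $\tilde{\mathsf P}_t$ are forward as well as backward extensions. Under either of them $\xi_x$ therefore has zero conditional mean, given the plane which does not contain $x$. By the mixing of the chains, $\langle F\xi_x\rangle$ decays exponentially in the distance from $x$ to the support of a local function $F$. Differentiating the laws of the chains at $t_0$ gives
\begin{equation}\label{score}
\partial_t\mathsf P_t(F)=\sum_{x\in\Pi_1}\langle F\xi_x\rangle,\qquad
\partial_t\tilde{\mathsf P}_t(F)=-\sum_{x\in\Pi_0}\langle F\xi_x\rangle .
\end{equation}
Differentiate the identities $\mathsf P_t(\xi_x)=0$ and $\tilde{\mathsf P}_t(\xi_x)=0$ and subtract. The terms $\langle\partial_t\xi_x\rangle$ cancel, and we get $\sum_y\langle\xi_x\xi_y\rangle=0$, where $y$ runs over both planes. Hence, for a finitely supported function $\chi$,
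\begin{equation}\label{MW}
\Big\langle\Big(\sum_x\chi_x\xi_x\Big)^2\Big\rangle=-\frac12\sum_{x,y}\langle\xi_x\xi_y\rangle(\chi_x-\chi_y)^2 .
\end{equation}
Take $\chi_x=\max\{0,\,1-\log(1+|x|)/\log R\}$. As $R\to\infty$ it tends to $1$ pointwise, while \eqref{MW} is $O(1/\log R)$. So $\sum_x\langle F\xi_x\rangle=0$ for every local $F$. If $F$ depends only on $\Pi_1$, the terms with $x\in\Pi_0$ vanish, and \eqref{score} shows that $\mu_t$ does not depend on $t$.

As $t\to u_1+\pi$, by \eqref{special} the kernel $\pi_x$ tends to the one which copies the spin at $x-f_1-f_3$. Thus $\mu_t$ is the translate of $\mu$ by $f_1+f_3$. From the other end of the arc, it is also the translate by $f_2+f_3$. So $\mu$ is invariant under $f_1-f_2$. Replacing $u_2$ by $u_2+\pi$ gives invariance under $f_1+f_2$. We have proved that \emph{every Gibbs state is translation invariant.}

\subsection{Change of a rapidity}

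Repeating the forward extension we obtain a stationary Markov chain of planes, that is, a translation invariant measure on $\mathbb Z^3$. Let $\nu$ be its marginal on the plane $x_2=0$.

The argument of Section~3.1 also applies to the half-layer of cubes with $z_3=n$, $z_2<0$. The chains are then half-infinite, and one row of side faces survives in \eqref{layer}. Applying it for $n=0,1,2,\dots$ in turn, we find that the marginal on the bent surface
\begin{equation}\label{bent}
\{x_3=0,\ x_2\ge0\}\cup\{x_2=0,\ x_3\ge0\}
\end{equation}
is a Gibbs state. By translation invariance $\nu\in\G(u_1,u_3)$.

By construction $\sigma_x$ has the conditional law $\pi_x$, given all the spins at sites $y$ with $y_l<x_l$ for at least one $l$. This property is symmetric in the three directions. It shows that the planes $x_2=1,2,\dots$ arise from $\nu$ by forward extensions in the second direction. So $\nu$ determines $\mu$ on a half-plane, and hence everywhere. This gives the following statement.

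\stat{$Z$-invariance of Gibbs states}{There is an injective map $\mu\mapsto\nu$ from $\G(u_1,u_2)$ to $\G(u_1,u_3)$. The states $\mu$ and $\nu$ agree with one Gibbs state of the surface \eqref{bent} on its two halves. In particular they have the same marginal on the line in the direction $u_1$.}

\section{The model at unitary rapidities}

\subsection{The elementary operators}

In Sections 4 and 5 we let $0\le k'<1$, and a real number $p$ denotes the rapidity
\begin{equation}\label{unit}
x_p=k^{-1/N}(1-k'e^{-ip})^{1/N},\qquad y_p=k^{-1/N}(1-k'e^{ip})^{1/N},\qquad s_p=e^{ip/N},
\end{equation}
with principal branches. On a chain of spins let $Z_J=\w^{\sigma_J}$, and let $X_J$ increase $\sigma_J$ by one. The operators
\[
w_{2J}=X_J,\qquad w_{2J+1}=Z_JZ_{J+1}^{-1}
\]
satisfy $w_{n+1}w_n=\w\, w_nw_{n+1}$ and otherwise commute. Define
\begin{equation}\label{gates}
g_{2J}(p,q)=c_{pq}\sum_{n=0}^{N-1}\Wb_{pq}(n)X_J^n,\qquad g_{2J+1}(p,q)=W_{pq}(\sigma_J-\sigma_{J+1}),
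\end{equation}
where $c_{pq}=(\sum_n|\Wb_{pq}(n)|^2)^{-1/2}$. Each $g_n$ is a function of $w_n$. Up to conventions, these are the factors of the sine-Gordon evolution operator on a constant background \cite[Section~5.2]{Baz}.

The arguments of $x_p$ and $y_p$ are smaller than $\pi/2N$ in modulus, so no denominator in \eqref{W} vanishes for $n\le N-1$. Hence the $g_n$ are real-analytic in $(k',p,q)$, including $k'=0$. They have period $2\pi N$ in $p$ and $q$. Since $y=\bar x$ and $|s|=1$, formulas \eqref{W} and \eqref{Four} show that they are unitary. Moreover $g_n(p,p)=1$, and \eqref{STR} gives
\begin{equation}\label{YBE}
g_n(p,q)\,g_{n+1}(p,r)\,g_n(q,r)\ \propto\ g_{n+1}(q,r)\,g_n(p,r)\,g_{n+1}(p,q)
\end{equation}
for both parities of $n$. Here and below, identities which hold for generic parameters extend by continuity. Finally, let $\hat n_J\in\{0,\dots,N-1\}$ be the residue of $\sigma_J-\sigma_{J+1}$. Then
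\begin{equation}\label{zeroT}
g_{2J}=1,\qquad g_{2J+1}=e^{i(p-q)\hat n_J/N}\qquad\text{at }k'=0 .
\end{equation}

\subsection{Loss of memory along a rapidity line}

Write $S^{pq}_{[m,n]}=g_n(p,q)\cdots g_{m+1}(p,q)g_m(p,q)$, and $O^S=S^{-1}OS$. There is a unique expansion
\begin{equation}\label{expand}
(X_0^a)^{S}=\sum_{b=0}^{N-1}A_{ab}\,X_{-\ell}^b,\qquad S=S^{pq}_{[-2\ell,-1]},
\end{equation}
in which the $A_{ab}$ act on the sites $-\ell,\dots,0$ and commute with $Z_{-\ell}$. Put
\[
\eta_\ell(p,q)=\max_{a\ne0}\sum_{b\ne0}\|A_{ab}\|,
\]
where $\|\cdot\|$ is the operator norm. The $A_{ab}$ commute with all $g_n$, $n<-2\ell$, so further conjugations affect only the terms with $b\ne0$. This gives
\begin{equation}\label{submult}
\eta_{\ell+\ell'}\le\eta_\ell\,\eta_{\ell'},\qquad\text{and clearly}\qquad \eta_1(p,q)\le C|p-q| .
\end{equation}
Call the pair $(p,q)$ \emph{good} if $\eta_\ell\to0$. The decay is then exponential. Expanding any local operator $O$ in the same way, we see that $O^{S}$, $S=S^{pq}_{[m,n]}$, then converges in norm, exponentially fast, as $m\to-\infty$.

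\stat{Loss of memory}{Every real pair $(p,q)$ is good.}

By \eqref{submult} close pairs are good. It suffices to show that $(p,r)$ is good whenever $(p,q)$ and $(q,r)$ are. Take one line $r$, then $2m$ lines $q$, then $2\ell$ lines $p$, and reverse the order of these three groups in two ways. With $n=2\ell+2m$, repeated use of \eqref{YBE} gives
\begin{equation}\label{braid}
S^{qr}_{[-2m,-1]}\,S^{pr}_{[-n,-2m-1]}\,B\ \propto\ B'\,S^{pr}_{[-2\ell,-1]}\,S^{qr}_{[-n,-2\ell-1]} .
\end{equation}
Here $B=S^{pq}_{[1-n,-2m]}\cdots S^{pq}_{[-2\ell-1,-2]}S^{pq}_{[-2\ell,-1]}$, and $B'$ is $B$ with all indices lowered by one. Conjugate $X_0$ by both sides.

On the left, the first factor turns $X_0$ into an operator within $\eta_m(q,r)$ of its component $A_{10}$. This component commutes with the second factor. For fixed $m$ and $\ell\to\infty$, the operator $A_{10}^{\,B}$ tends in norm to a quasi-local operator $Y$, because conjugation by $B$ is a composition of $2m$ isometries, each of which converges pointwise.

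On the right, $B'$ commutes with $X_0$, and the second factor turns $X_0$ into the operator $Y_\ell$ which appears in \eqref{expand} for the pair $(p,r)$. The last factor commutes with $Y$ in the limit. Therefore
\[
\limsup_{\ell\to\infty}\|Y_\ell-Y\|\le\eta_m(q,r).
\]
Now $\eta_\ell(p,r)\le C\|[Y_\ell,Z_{-\ell}]\|$ and $[Y,Z_{-\ell}]\to0$. Hence $\limsup\eta_\ell(p,r)\le2C\eta_m(q,r)$, and $m\to\infty$ completes the proof.

The estimate is stable. Submultiplicativity uses neither unitarity nor homogeneity, and for one $\ell$ the inequality $\eta_\ell<1/2$ is an open condition. Restrict $k'$ to a compact interval $[0,k_1']$, $k_1'<1$. By compactness the exponential decay is uniform when $(k',q)$ varies in a complex neighbourhood of its real range. It remains so for $g_n=g_n(p_n,q)$, where $\mathbf p=(p_n)$ is any sequence with values in a sufficiently short real interval. We work in this setting from now on.

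Call an operator \emph{localized at $J$} if it is holomorphic in such a neighbourhood and, for every $\ell$, lies within $Ce^{-c\ell}$ of an operator which involves only the spins and the $p_n$ within distance $\ell$ of $J$. The constants must not depend on $J$ or on the parameters. We have shown that
\begin{equation}\label{dens}
e_n(q)=\lim_{m\to-\infty}\big(i\,g_n^{-1}\partial_qg_n\big)^{S_{[m,n-1]}},\qquad
\rho_J=\frac1{2\pi}\int_0^{2\pi N}\big(e_{2J}(q)+e_{2J+1}(q)\big)\,dq
\end{equation}
are localized. They are Hermitian for real parameters. For a local $O$ the operator
\begin{equation}\label{tau}
\tau_q(O)=\lim_{m\to-\infty,\ n\to\infty}O^{S_{[m,n]}}
\end{equation}
is localized as well. Charges of this type are known to be quasi-local in the Hilbert--Schmidt sense for the Heisenberg chain \cite{IMP}. Here we need the operator norm.

\subsection{The integer charge}

On a ring of $L$ sites consider the transfer matrix
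\begin{equation}\label{T}
T_{\mathbf p}(q)_{\sigma\sigma'}=\prod_{J=1}^Lc_{p_{2J}q}\,\Wb_{p_{2J}q}(\sigma_J-\sigma'_J)\,W_{p_{2J+1}q}(\sigma_J-\sigma'_{J+1}).
\end{equation}
Localized operators are placed on the ring by truncation at distance $L/4$. The sign $\simeq$ means equality up to $O(e^{-cL})$ in norm, uniformly in the real parameters. Each derivative of the operators below is bounded by a power of $L$. By the interpolation inequality for derivatives, a relation $\simeq$ may therefore be differentiated.

Cut the ring between the sites $L$ and $1$. Write the weight at the cut as $W(n)=\sum_a\kappa_a\w^{an}$, and let $S=S_{[2,2L]}$. Then
\[
T=\sum_a\kappa_aZ_L^a\,S\,Z_1^{-a}=S\sum_a\kappa_a\,(Z_L^S)^a\,Z_1^{-a}.
\]
By loss of memory, $Z_L^S$ is exponentially close to a unitary of order $N$ which commutes with $Z_1$. Since $|W(n)|=1$, the matrix $T$ is exponentially close to a unitary. To differentiate the $n$-th weight, choose the cut opposite to it. The derivative replaces $S$ by $-iSe_n$, up to $\simeq$, and $e_n$ almost commutes with $Z_1$. Thus for large $L$
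\begin{equation}\label{H}
H(q):=i\,T(q)^{-1}\partial_qT(q)\simeq\sum_ne_n(q).
\end{equation}

The usual commutation relation of transfer matrices \cite{BBP} reads $T'(q)T(r)\propto T'(r)T(q)$, where $T'$ corresponds to $p'_n=p_{n+1}$. For equal $p_n$ the matrices $T(q)$ commute for all points $q$ of the curve. The logarithmic derivative in $r$ shows that $T(q)H(r)T(q)^{-1}$ depends on $q$ only through an additive scalar. So $[H(q),H(r)]$ is a scalar, and it vanishes because it is traceless. Hence $T(q)=T(0)\exp(-i\int_0^qH)$. As $T$ is periodic, the winding number
\begin{equation}\label{Q}
\mathbf Q=\frac1{2\pi}\int_0^{2\pi N}H(q)\,dq\qquad\text{satisfies}\qquad e^{2\pi i\mathbf Q}=1,\qquad \mathbf Q\simeq Q:=\sum_J\rho_J .
\end{equation}
At $k'=0$ we have $\mathbf Q=Q=\sum_J\hat n_J$ by \eqref{zeroT}.

\subsection{The vacuum states}

We now use quasi-adiabatic continuation \cite{HW,BMNS}, which is particularly simple for an integer spectrum. Let a dot denote $\partial/\partial k'$, and define
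\begin{equation}
D=\frac1{2\pi}\int_0^{2\pi}t\,e^{itQ}\dot Q\,e^{-itQ}\,dt,\qquad \dot V=-iDV,\qquad V|_{k'=0}=1 .
\end{equation}
By \eqref{Q} we have $e^{2\pi iQ}\simeq1$, and its derivative gives $\int_0^{2\pi}e^{itQ}\dot Qe^{-itQ}dt\simeq0$. Integration by parts now yields $i[Q,D]\simeq\dot Q$. Therefore
\begin{equation}\label{conj}
V^{-1}\mathbf Q\,V\simeq V^{-1}Q\,V\simeq\sum_J\hat n_J .
\end{equation}
Let $|a\rangle$ be the state with all spins equal to $a$, and $\Psi_a=V|a\rangle$. For large $L$ the lowest eigenvalue of $\mathbf Q$ is $0$, and its spectral projector is
\begin{equation}\label{P}
\mathbf P=\frac1{2\pi}\int_0^{2\pi}e^{it\mathbf Q}dt\simeq\sum_{a=0}^{N-1}|\Psi_a\rangle\langle\Psi_a| .
\end{equation}

By Appendix~A, $D$ is a sum of localized operators. By the same appendix, $\gamma(O)=\lim_{L\to\infty}V^{-1}OV$ is an automorphism of the infinite chain, and $\gamma^{\pm1}$ map local operators to localized ones. It commutes with the shift of all spins. Define
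\begin{equation}\label{vac}
\varphi_a(O)=\langle a|\gamma(O)|a\rangle,\qquad \varphi_a(Z_0^j)=\w^{aj}M_j .
\end{equation}
These states have exponentially decaying correlations. For $p_n\equiv p$ the function $M_j$ is real-analytic in $k'\in[0,1)$, and it equals $1$ at $k'=0$.

\stat{Characterization of the vacua}{Let $p_n\equiv p$. Every translation invariant state $\varphi$ of the infinite chain with $\varphi(\rho_0)=0$ is a convex combination of $\varphi_0,\dots,\varphi_{N-1}$.}

Indeed, \eqref{conj} says that $\sum\rho_J\simeq\sum\gamma^{-1}(\hat n_J)$. Evaluate both sides in the restriction of $\varphi$ to $L$ sites and divide by $L$. In the limit we get $\varphi(\gamma^{-1}(\hat n_J))=0$. So in the state $\varphi\circ\gamma^{-1}$ all spins are equal with probability one, and this state is a mixture of the states $|a\rangle$.

\section{The order parameter}

In this section we prove that
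\begin{equation}\label{M}
M_j=(1-k'^2)^{j(N-j)/2N^2}.
\end{equation}
By analyticity it is enough to identify the Taylor series at $k'=0$.

\subsection{Independence of the rapidity}

Let $\mathbf p^*$ be $\mathbf p$ with $p_{n-1}$ and $p_n$ exchanged, and let $g=g_n(p_n,p_{n-1})$. By \eqref{YBE},
\[
T_{\mathbf p^*}(q)\,g\ \propto\ g_{n-1}(p_n,p_{n-1})\,T_{\mathbf p}(q).
\]
So $\mathbf Q_{\mathbf p^*}$ and $g\,\mathbf Q_{\mathbf p}\,g^{-1}$ differ by a constant, which is zero since both have lowest eigenvalue $0$. Hence $g\Psi_0(\mathbf p)\simeq\sum_ac_a\Psi_a(\mathbf p^*)$ for some numbers $c_a$.

The vector $\Psi_a$ is an eigenvector of $VZ_JV^{-1}$ with eigenvalue $\w^a$. If $J$ is opposite to $g$ on the ring, then up to $\simeq$ this operator commutes with $g$ and is the same for $\mathbf p$ and $\mathbf p^*$. It follows that $c_a\simeq0$ for $a\ne0$. For $n\ne0$ the operator $g$ commutes with $Z_0$, and we conclude that $M_j(\mathbf p^*)=M_j(\mathbf p)$.

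Let $p$ and $p'$ be close. Take $p_n=p'$ for $|n|\le m$ and $p_n=p$ otherwise. Exchanges with $n\ne0$ move all the lines $p'$ arbitrarily far from the origin. Since $\gamma(Z_0^j)$ is localized, $M_j(\mathbf p)=M_j(p)$. Letting $m\to\infty$ gives $M_j(p')=M_j(p)$. Thus \emph{$M_j$ does not depend on $p$.}

\subsection{Reduction to free parafermions}

Let $p_n\equiv p$ and put
\[
\alpha=k'e^{ip},\qquad \beta=k'e^{-ip},\qquad x=(1-\beta)^{1/N},\qquad y=(1-\alpha)^{1/N}.
\]
Differentiating \eqref{W} at $q=p$ we find that $NH(p)$ equals, up to an additive constant,
\begin{equation}\label{Ham}
\mathcal H=\sum_J\phi(\hat n_J)+\sum_J\sum_{n=1}^{N-1}v_nX_J^n,
\end{equation}
where $\phi(0)=0$ and
\begin{equation}\label{coupl}
\phi(n)-\phi(n-1)=\frac{y^{1-N}-\w^nx^{1-N}}{y-\w^nx},\qquad
v_n=\frac{\alpha^{n/N}\beta^{1-n/N}}{x^N}\,\frac{(\w x/y)^n}{1-\w^n}.
\end{equation}
Here $\alpha^{n/N}\beta^{1-n/N}$ stands for $\beta s_p^{2n}$.

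Consider first an arbitrary operator of the form \eqref{Ham} on an interval with end spins fixed to $0$. Suppose that $\phi(1),\dots,\phi(N-1)$ lie in an open half-plane bounded by a line through $0$. At $v=0$ the eigenvalue $0$ is simple. Let $P$ be its perturbed spectral projector, and expand $\mathcal M_j=\tr(PZ_0^j)$ in powers of $v$. This series has the following properties.

\begin{itemize}
\item[(i)] Its coefficients are rational in $\phi$, and their denominators are products of nonempty sums of the numbers $\phi(n)$, $n\ne0$. It is unchanged if $\phi$ and $v$ are multiplied by a common factor.
\item[(ii)] A monomial $v_{n_1}\cdots v_{n_d}$ occurs only if $N$ divides $n_1+\dots+n_d$. This follows by conjugation with $\prod Z_J$.
\item[(iii)] Terms of degree $d$ do not depend on the ends of the chain, fixed or free, once these are farther than $d$ from the origin. To see this let $v$ depend on $J$. If $v$ vanishes at a site, the spin there is conserved and $P$ factorizes. So the sites entering a monomial form an interval containing $0$.
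\end{itemize}

On the ring the corresponding projector $P$ has rank $N$. A monomial of degree less than $L$ misses some site, and the argument in (iii) gives $N^{-1}\tr(PZ_0^j)^N=\mathcal M_j^N$ up to terms of degree $L$.

For the couplings \eqref{coupl}, fixed large $L$ and small $k'$ we have $P=\mathbf P$, because these projectors commute, are continuous in $k'$ and coincide at $k'=0$. By \eqref{P} and the localization of $\gamma(Z_0^j)$ we have $N^{-1}\tr(\mathbf PZ_0^j)^N\simeq M_j^N$, and this relation can be differentiated. So the Taylor series of $M_j$ is obtained by substituting \eqref{coupl} into $\mathcal M_j$.

A monomial of degree $d$ with $n_1+\dots+n_d=rN$ contributes $\alpha^r\beta^{d-r}$ times a rational function of $x,y$, and $r\le d\le rN$. We thus get a power series in $\alpha$ and $\beta$. Since it does not depend on $p$, it has the form
\begin{equation}\label{series}
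\mathcal M_j=\sum_{r\ge0}c_r(\alpha\beta)^r .
\end{equation}
Only finitely many monomials contribute to the coefficient of $\alpha^r$. This coefficient is therefore a rational function of $x$, and it equals $c_r(1-x^N)^r$ identically. We evaluate it at $x=0$. After multiplication by $x^{N-1}y$ the couplings \eqref{coupl} are regular there, with the values
\[
\phi(n)=\frac{\w}{1-\w}(\w^n-1),\qquad v_n=\frac{\w}{1-\w}\,\alpha^{1/N}\delta_{n,1}.
\]
None of the denominators in (i) vanishes. Hence $\sum c_r\alpha^r$ is the series $\mathcal M_j$ of Baxter's free parafermion chain \cite{Bax89,Fen},
\begin{equation}\label{free}
\sum_JZ_JZ_{J+1}^{-1}+\alpha^{1/N}\sum_JX_J .
\end{equation}

\subsection{A determinant formula}

Take spins $\sigma_1,\dots,\sigma_m$, fix $\sigma_0=0$, and let $h_l=b_l^{1/N}w_l$ with $b_l>0$, $l=1,\dots,2m$. Let $G$ be the $m\times(m+1)$ matrix whose nonzero entries are $G_{ll}=\sqrt{b_{2l-1}}$ and $G_{l,l+1}=\sqrt{b_{2l}}$, and put $\mathsf J=G^tG$. For a matrix $A$ let $\det_nA$ be its upper left $n\times n$ minor.

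\stat{The minor formula}{The eigenvalue of $h_1+\dots+h_{2m}$ with the largest real part is simple. Its spectral projector $P$ satisfies, for $1\le n<m$ and $1\le j\le N$,
\begin{equation}\label{minor}
\tr\big(P\,(h_1h_3\cdots h_{2n-1})^j\big)=\det\nolimits_n\mathsf J^{\,j/N}.
\end{equation}}

The proof is in Appendix~B. For the layered Ising model a formula of this type, with $\mathsf J^{1/2}$, is due to Chelkak, Hongler and Mahfouf \cite{CHM}.

For the chain \eqref{free} we have $b_{2l-1}=1$, $b_{2l}=\alpha$ and $h_1h_3\cdots h_{2n-1}=Z_n^{-1}$. Away from its corners $\mathsf J$ is the Toeplitz matrix with the symbol $f(z)=(1+\sqrt\alpha\,z)(1+\sqrt\alpha/z)$. Put $\theta=j/N$. Since $\det_n\mathsf J=1$, the logarithm of \eqref{minor} equals
\begin{equation}\label{cut}
\log\det\nolimits_n\mathsf J^{\theta}-\theta\log\det\nolimits_n\mathsf J .
\end{equation}
Work to a fixed order in $\sqrt\alpha$, with $n$ and $m-n$ large. The lower right corner then plays no role, and we can expand \eqref{cut} in powers of $\mathsf J-1$ as a sum over closed walks. The walks which stay in $\{1,\dots,n\}$ cancel, so only those crossing the cut at $n$ remain.

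The same expression for a long interval in the doubly infinite Toeplitz matrix has two cuts, which contribute equally by reflection. By the strong Szeg\H{o} theorem \cite{DIK}, the Toeplitz determinants of $f^\theta$ tend to $\exp(\theta^2\sum_{r\ge1}\alpha^r/r)=(1-\alpha)^{-\theta^2}$, uniformly for small complex $\alpha$. So \eqref{cut} tends to $\frac12\theta(1-\theta)\log(1-\alpha)$ in every order. This is symmetric under $j\to N-j$. Thus $\sum c_r\alpha^r=(1-\alpha)^{\theta(1-\theta)/2}$, and \eqref{series} with $\alpha\beta=k'^2$ proves \eqref{M}.

\section{The connection of the Gibbs states and the quantum chain}

For $k>0$ the physical rapidity $u=0$ is the unitary rapidity $p_0=-\arcsin k$. A physical rapidity with small $u$ is given by \eqref{unit} at the complex point
\[
q(u)=v-\frac\pi2-i\log\frac{\sin v+k\sin u}{k'},\qquad q(0)=p_0,\qquad q'(0)\ne0 .
\]
For $k=0$ we use a different parameter. By \eqref{W} and \eqref{Four}, the operators $g_n$ of the model $(0,u)$ are proportional to $g(w_n)$, where
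\begin{equation}\label{FZ}
g(1)=1,\qquad\frac{g(w)}{g(\w^{-1}w)}=\frac{z-\w^{-1/2}w}{1-z\,\w^{-1/2}w},\qquad z=e^{iu/N}.
\end{equation}
With $z=e^{q-p}$ and real $p,q$ these operators are unitary and analytic, equal $1$ at $p=q$, and satisfy \eqref{YBE}. So Section~4.2 applies to them, locally uniformly in $q$. In this case we set $p_0=0$ and $q(u)=iu/N$. In both cases we take $p_n\equiv p_0$.

\subsection{The quantum state of a row}

Let $\mu\in\G(0,u)$, $0<u<\pi$. Number the spins of the row $b$ so that $\sigma_J$ sits at $2J-b+be^{iu}$. The weight between a row $\sigma$ and the row $\sigma'$ above it is then as in \eqref{T}.

Let $O$ be an operator on a finite set of sites, and let $\sigma$ be the configuration on this set in the row $b$. Denote by $W_-(\sigma)$ and $W_+(\sigma)$ the products of the weights joining these spins to the rows below and above. Define
\begin{equation}
[O]_b=\sum_{\tilde\sigma}\frac{W_-(\tilde\sigma)}{W_-(\sigma)}\,\langle\tilde\sigma|O|\sigma\rangle,\qquad \varphi_\mu(O)=\mu([O]_b).
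\end{equation}
The functional $\varphi_\mu$ is translation invariant and independent of $b$. On diagonal operators it is the marginal of $\mu$. By the Gibbs property, for any configurations $\sigma^0,\sigma^1,\sigma^2$ on the finite set,
\begin{equation}\label{sides}
\varphi_\mu\big(|\sigma^1\rangle\langle\sigma^2|\big)=\mu\Big(1_{\{\sigma=\sigma^0\}}\,\frac{W_-(\sigma^1)\,W_+(\sigma^2)}{W_-(\sigma^0)\,W_+(\sigma^0)}\Big).
\end{equation}
Taking $\sigma^0=\sigma^1$ or $\sigma^0=\sigma^2$, we see that either half-plane determines $\varphi_\mu$. The same holds on the surface \eqref{bent}. So \emph{the maps $\G(0,u)\to\G(0,u')$ of Section~3.3 preserve $\varphi_\mu$.}

Next we show that \emph{$\varphi_\mu$ is a positive functional.} We may take $u=\pi/2$. By \eqref{special} the weights are then symmetric under reflection in a row. By \eqref{sides} it suffices to show that $\mu$ is symmetric and reflection positive with respect to the row $0$. The Gibbs states with this property form a closed convex set $\G_+$.

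Let $F$ be a real local function. By translation invariance we may assume that it lives in the rows $0,\dots,2m$. On a ring, let $T_h$ be the transfer matrix across this strip with the additional weight $\exp(h\sum_JF_J)$, where $F_J$ are the horizontal translates of $F$. Consider the model made of copies of this strip, and the model in which the strip alternates with its mirror image. Let $\psi(h)$ and $\psi_*(h)$ be their pressures per strip and per site of the ring. The spectral radius of $T_h$ is at most $\|T_hT_h^t\|^{1/2}$. Hence $\psi\le\psi_*$, with equality at $h=0$.

For $h>0$ let $\mu_h$ be a limit, as $L\to\infty$, of the measures of the alternating model on the infinite cylinder. It is symmetric and reflection positive. By convexity,
\[
\mu(F)\le\psi'(0+)\le\psi_*'(0+)\le\mu_h(F).
\]
Letting $h\to0$ we obtain $\mu_*\in\G_+$ with $\mu(F)\le\mu_*(F)$. As $F$ is arbitrary, the Hahn--Banach theorem gives $\mu\in\G_+$.

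Positivity implies a bound which we need below. Let $O$ act on $\ell$ sites, and let $|O|$ be the matrix of the absolute values of its entries. Then
\begin{equation}\label{L1}
\mu\big(|[O]_b|\big)\le\varphi_\mu(|O|)\le N^\ell\|O\| .
\end{equation}

\subsection{From one row to the next}

Let $u>0$ be so small that $\eta_1(p_0,q)<1/N$ for $q=q(u)$. Let $\sigma$ and $\sigma'$ be the rows $0$ and $1$, and let $O$ act within $[m,n]$. Condition on all spins except $\sigma_m,\dots,\sigma_n$. The weights above these spins are proportional to the matrix elements of $S=S_{[2m,2n+1]}$, and the weights below them form a covector $\langle\lambda|$. The conditional mean of $[O]_0$ is
\[
\langle\lambda|OS|\sigma'\rangle\big/\langle\lambda|S|\sigma'\rangle .
\]
Let $O'$ act on $[m,n+1]$ and be diagonal at $n+1$. The conditional mean of $[O']_1$ is
\[
\langle\lambda|S\,EO'E^{-1}|\sigma'\rangle\big/\langle\lambda|S|\sigma'\rangle ,
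\]
where $E$ is the diagonal operator $W(\sigma_{m-1}-\sigma'_m)$ at the site $m$. The two means agree for $O'=E^{-1}O^SE$.

The operator $E$ takes $N$ values, and for each of them $\|O'-O^S\|\le C\eta_1^{|m|}$. By \eqref{L1} we may drop $E$ and pass to the limit $m\to-\infty$ in $L^1(\mu)$. If $\mathcal F_1$ denotes the spins in the rows $b\ge1$, the result is
\begin{equation}\label{step}
\mu\big([O]_0\,\big|\,\mathcal F_1\big)=\lim_{m\to-\infty}\mu\big([O^S]_1\,\big|\,\mathcal F_1\big).
\end{equation}
We draw three conclusions, all for small $u$.

(a) Taking the mean of \eqref{step} gives $\varphi_\mu(\tau_{q(u)}O)=\varphi_\mu(O)$.

(b) The state $\varphi_\mu$ determines $\mu$. Indeed, for a local function $F_b$ of the row $b$ we have $[O]_bF_b=[OF_b]_b$. By \eqref{step} and induction on the number of rows, $\varphi_\mu$ determines all the means $\mu([O]_0F_0F_1\cdots F_r)$.

(c) Let $\varepsilon=\partial_u\log\big(\Wb_{0u}(\sigma_n-\sigma_n')W_{0u}(\sigma_n-\sigma'_{n+1})\big)$. Repeat the computation with $OS$ replaced by the result of differentiating the two factors $g_{2n+1}g_{2n}$ of $S$. It gives
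\begin{equation}\label{energy}
\mu(\varepsilon)=-i\,q'(u)\,\varphi_\mu\big(e_0(q)+e_1(q)\big)+C(u),
\end{equation}
where $C(u)$ comes from the normalization in \eqref{gates} and does not depend on $\mu$.

\subsection{The case $0<k<1$}

The pressure of the model $(0,u)$ is locally Lipschitz in $u$, and so it is differentiable almost everywhere. At a point of differentiability all Gibbs states, being translation invariant, give the same value to $\varepsilon$.

The set of states $\varphi_\mu$, $\mu\in\G(0,u)$, does not depend on $u$. For each of them $\varphi_\mu(e_0(q)+e_1(q))$ is holomorphic near the real $q$-axis. By \eqref{energy} any two of these functions agree at $q(u)$ for almost all small $u>0$, so they agree identically. By \eqref{dens}, \emph{the number $\varphi_\mu(\rho_0)$ is the same for all Gibbs states.}

We compute it for one state. Let $\Omega$ be the normalized Perron--Frobenius vector of the model $(0,\pi/2)$ on a large ring. By \eqref{special} the transpose of the transfer matrix differs from it by a translation, so $\Omega$ is also the left eigenvector. Its eigenvalue is simple and the transfer matrices commute. Hence $\Omega$ is an eigenvector of $\mathbf Q$, with an eigenvalue which is an integer and is continuous in $k'\in(0,k_1']$.

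As $k'\to0$, formula \eqref{ratio} gives $W_{0,\pi/2}(n)\to\delta_{n,0}$. So $\Omega$ concentrates on constant configurations, while $\mathbf Q\to\sum\hat n_J$. The integer is therefore $0$, and $\langle\Omega|Q|\Omega\rangle\simeq0$ for all $k'\le k_1'$. A limit $\mu$ of the cylinder measures has $\varphi_\mu=\lim\langle\Omega|\cdot|\Omega\rangle$, and thus $\varphi_\mu(\rho_0)=0$.

By the characterization of the vacua, every $\varphi_\mu$ is a mixture of the $\varphi_a$. In the state $\varphi_a$ the averages of $\w^\sigma$ over long intervals of a row converge to $\w^aM_1$, and by \eqref{M} these $N$ numbers are distinct. For an extremal $\mu$ the averages converge to a constant, so $\varphi_\mu$ is one of the $\varphi_a$. By symmetry all values of $a$ occur. For small $u$, each occurs only once by (b). Together with \eqref{vac} and \eqref{M} this proves Theorem~1 for the rapidities $(0,u)$ with small $u$.

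Suppose finally that the theorem holds for $(u_1,u_3)$, and let $\mu\in\G(u_1,u_2)$ be extremal. Its image $\nu\in\G(u_1,u_3)$ has the same marginal on a line. By the argument with the averages, $\nu$ is one of the $N$ pure phases. The map $\mu\mapsto\nu$ is injective and commutes with the shift of spins. So the theorem holds for $(u_1,u_2)$. Two such steps reach any pair of rapidities, and Theorem~1 is proved.

\subsection{The case $k=0$}

Now the weights depend only on $u'-u$, so it suffices to consider an extremal $\mu\in\G(0,u)$. Write $\varphi=\varphi_\mu$ and $m_j=\mu(\w^{j\sigma})$. The same $\varphi$ belongs to a Gibbs state for every small $u$. By (a) and analytic continuation, $\varphi\circ\tau_q=\varphi$ for all real $q$.

Let $q\to\infty$. This is the braid limit of the weights \cite{Jones}, in which \eqref{FZ} becomes $g(w)/g(\w^{-1}w)=-\w^{1/2}w^{-1}$. In this limit
\[
g_{n+1}^{-1}w_ng_{n+1}=-\w^{-1/2}w_{n+1}w_n,\qquad g_n^{-1}w_{n+1}g_n=-\w^{1/2}w_{n+1}w_n^{-1}.
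\]
So for large $q$, conjugation by $g_{n+1}g_n$ takes $w_n$ to $w_{n+1}+o(1)$. The remaining factors $g_{n-1},g_{n-2},\dots$ in \eqref{tau} are unitary and commute with $w_{n+1}$. Hence $\tau_q(w_n)\to w_{n+1}$ in norm, and $\varphi$ is invariant under the Kramers--Wannier duality $w_n\to w_{n+1}$. In particular, for $Y_R=(X_1\cdots X_R)^j$,
\[
\varphi(Y_R)=\varphi(Z_0^jZ_R^{-j})\longrightarrow|m_j|^2\qquad(R\to\infty).
\]
The average $A_R=R^{-1}(Z_1^j+\dots+Z_R^j)$ satisfies $A_RY_R=\w^{j^2}Y_RA_R$, and $\varphi(|A_R-m_j|^2)\to0$. By the Cauchy--Schwarz inequality, $(1-\w^{j^2})\,m_j|m_j|^2=0$. This proves Theorem~2.

\section{Concluding remarks}

The proof identifies the phases of the model without computing any eigenvalue of its transfer matrix. Sections 3 and 4.2 use only general properties of the weights: the star-triangle relation, the initial and crossing conditions, and positivity or unitarity. We expect them to be useful for other solvable models.

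Several questions remain open. At $k=0$ we have not proved uniqueness of the Gibbs state, and for $N$ with a square factor we have not excluded order in the harmonics $j$ with $N\mid j^2$. For $k>0$ we have not determined the correlation length. It would also be natural to look for the integer charge on the non-constant sine-Gordon backgrounds of \cite{Baz}.

\appendix
\section{Evolution of localized operators}

Let $D(t)=\sum_JD_J(t)$ be continuous in $t$ on a compact interval, with $D_J$ localized at $J$ and Hermitian for real $k'$. We claim that the Heisenberg evolution generated by $D$, and its inverse, map localized operators to localized ones, in a possibly smaller complex neighbourhood. For real $k'$ the results on the ring and on the infinite chain agree up to $\simeq$.

For real $k'$ this is the standard consequence of the Lieb--Robinson bound for exponentially decaying interactions \cite{NSY}: a change of the terms at distance greater than $\ell$ changes an evolved local operator by $O(e^{-c\ell})$.

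Let $k'$ be complex, within $\delta$ of a real value $k_0'$, and pass to the interaction picture with respect to $D|_{k'_0}$. By the real case and Cauchy's estimate, the perturbation is a sum $K=\sum_IK_I$ over intervals, with $\sum_{I\ni J}e^{c|I|}\|K_I\|\le C\delta$ for all $J$ and some $c>0$. Let $\|O\|_c$ be the infimum of $\sum e^{c|I|}\|O_I\|$ over the decompositions of $O$ into terms on intervals containing a given site. For $c''<c'\le c$ we have
\[
\|[K,O]\|_{c''}\le\frac{2C\delta}{e\,(c'-c'')}\,\|O\|_{c'} .
\]
So an $n$-fold commutator has norm $\|\cdot\|_{c/2}$ at most $n!\,(4C\delta/c)^n\|O\|_c$. Time ordering cancels the factor $n!$. For small $\delta$ the Dyson series converges uniformly in the volume, which gives both the holomorphy and the exponential bound. For the operator $V$ of Section~4.4 we use the time $t\in[0,1]$ and the generator $k'D(tk')$.

\section{Derivation of the minor formula}

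We use separation of variables, in the spirit of \cite{GIPS,GMN}. For an interval $A$ of indices put
\[
P_A(z)=\sum_B(-1)^{|B|}\,z^{\lceil|A|/2\rceil-|B|}\prod_{l\in B}h_l ,
\]
where $B$ runs over the subsets of $A$ without two consecutive elements. Let $\mathcal P_A$ be the same polynomial with $b_l$ in place of $h_l$. We need two known facts \cite{Tar,Fen}, valid for arbitrary couplings:
\begin{equation}\label{known}
[P_A(z),P_A(z')]=0,\qquad \prod_{r=0}^{N-1}P_A(\w^rz)=\pm\mathcal P_A(z^N).
\end{equation}

Write $P_1=P_{[1,2n-1]}$ and $P_2=P_{[2n+2,2m]}$. Deleting the row and the column $n+1$ from $\mathsf J$ leaves two blocks. By the Cauchy--Binet formula their characteristic polynomials are $\mathcal P_1$ and $\mathcal P_2$, and that of $\mathsf J$ is $z\mathcal P_{[1,2m]}$. Thus each of $\mathcal P_1$, $\mathcal P_2$, $\mathcal P_{[1,2m]}$ has positive simple roots. Denote those of $\mathcal P_1$ by $T_1,\dots,T_n$ and those of $\mathcal P_2$ by $T_{n+1},\dots,T_m$. By continuity we may assume that all the $T_l$ are distinct.

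By \eqref{known}, an eigenvalue of $P_1$, $P_2$ or $P_{[1,2m]}$ is obtained by choosing an $N$-th root of each root of the corresponding $\mathcal P$. Every choice occurs exactly once on the spins on which the operator acts. This is evident when every second coupling vanishes and the others are distinct, and it persists by continuity. So $P_1,P_2$ have a joint eigenbasis $|t\rangle$, labelled by all $t=(t_1,\dots,t_m)$ with $t_l^N=T_l$. In this basis $h_1h_3\cdots h_{2n-1}=t_1\cdots t_n$. Since $\sum h_l$ is the sum of the roots of $P_{[1,2m]}$, its eigenvalue with the largest real part is simple. It corresponds to $\Lambda(z)=\prod_a(z-\zeta_a)$ with all $\zeta_a>0$.

From the definition,
\[
P_{[1,2m]}=P_1P_2-C_1P_2-P_1C_2,\qquad C_1=h_{2n}P_{[1,2n-2]},\qquad C_2=h_{2n+1}P_{[2n+3,2m]} .
\]
The operator $C_1$ commutes with $P_2$ and satisfies
\[
\w P_1(z)h_{2n}-h_{2n}P_1(z)=(\w-1)\,z\,C_1(z),\qquad [P_1(z),C_1(z')]=[P_1(z'),C_1(z)].
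\]
The first relation is immediate. The second is the part linear in $h_{2n}$ of the commutativity of $P_{[1,2n]}=P_1-C_1$.

Let $c(z)\ne0$ be a matrix element of $C_1(z)$, and let $f,\tilde f$ be the eigenvalues of $P_1$ on its left and right. By the first relation $\w f-\tilde f$ is a nonzero multiple of $zc$. In particular $\tilde f(0)=\w f(0)$, so $f\ne\tilde f$. By the second relation $c\propto f-\tilde f$. Hence $\tilde f/f=(z-\w t_l)/(z-t_l)$ for one of the roots $t_l$ of $f$, and $c\propto f/(z-t_l)$. The same holds for $C_2$, with $\w^{-1}$ in place of $\w$.

Thus the diagonal elements of $P_{[1,2m]}(z)$ are $\prod_l(z-t_l)$, and its off-diagonal elements have the form
\[
\langle t|P_{[1,2m]}(z)|t'\rangle=\kappa\prod_{r\ne l}(z-t_r),
\]
where $t'$ differs from $t$ in one entry: $t'_l=\w t_l$ if $l\le n$, and $t_l'=\w^{-1}t_l$ if $l>n$. At $z=t_l$ this is the only element in the row $t$ which can be nonzero. At $z=t'_l$ it is the only such element in the column $t'$. So the right and left eigenvectors satisfy
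\[
\Lambda(t_l)\psi^R(t)=\kappa\prod_{r\ne l}(t_l-t_r)\,\psi^R(t'),\qquad
\Lambda(t'_l)\psi^L(t')=\kappa\prod_{r\ne l}(t'_l-t_r)\,\psi^L(t).
\]
The roots $\zeta_a^N$ strictly interlace the $T_l$, so $\Lambda(t_l)\ne0$. It follows that
\begin{equation}
\langle t|P|t\rangle=\text{const}\cdot\prod_{r<l}(t_l-t_r)\Big/\prod_l\Lambda(t_l).
\end{equation}

Put $j_l=j$ for $l\le n$ and $j_l=N$ for $l>n$. Below, $\propto$ hides nonzero factors independent of $j$. The left side of \eqref{minor} is proportional to the determinant of the sums
\[
\sum_{t^N=T_l}\frac{t^{\,r+j_l}}{\Lambda(t)}=NT_l\sum_{a}\frac{\zeta_a^{\,r-1}}{\Lambda'(\zeta_a)}\,\frac{\zeta_a^{\,j_l}}{T_l-\zeta_a^N},\qquad r=0,\dots,m-1 .
\]
This equality is the residue theorem for $t^{r+j_l-1}/((t^N-T_l)\Lambda(t))$, which has no residue at $0$ or $\infty$ because $1\le j_l\le N$. The determinant factorizes, and the left side of \eqref{minor} is proportional to $\det[\zeta_a^{j_l}/(T_l-\zeta_a^N)]$.

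Let $\psi_a$ be the eigenvectors of $\mathsf J$ with the eigenvalues $\zeta_a^N$. Let $\chi_l$ be those of the two blocks, extended by zero, and let $\delta_r$ be the standard basis. Then $\mathsf J\chi_l=T_l\chi_l+d_l\delta_{n+1}$ with $d_l\ne0$, so that $(\chi_l,\psi_a)=d_l\psi_a(n+1)/(\zeta_a^N-T_l)$. Here $\psi_a(n+1)\neq0$, since otherwise $\psi_a$ would vanish. Therefore
\[
\det\Big[\frac{\zeta_a^{\,j_l}}{T_l-\zeta_a^N}\Big]\ \propto\ \det\big[(\chi_l,\mathsf J^{\,j_l/N}\psi_a)\big].
\]
Within each block we may replace the $\chi_l$ by the $\delta_r$. The kernel of $\mathsf J$ is spanned by a vector with no zero entries. So we may also replace the $\psi_a$ by the $\delta_r$, $r\ne n+1$, which form another basis modulo this kernel. Since $\mathsf J$ is tridiagonal, the resulting matrix is block triangular, and its determinant is proportional to $\det_n\mathsf J^{j/N}$. At $j=N$ both sides of \eqref{minor} equal $b_1b_3\cdots b_{2n-1}$. This fixes the constant and completes the proof.

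\end{document}
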